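# The Polynomial Wolff Axioms Imply the Kakeya Volume Bound for Curves and Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension, semialgebraic sets of bounded complexity are the only obstruction to Kakeya volume estimates. If a weighted collection of semialgebraic sets does not concentrate in any such set, then up to a factor $\delta^{-\varepsilon}$ it does not concentrate in any measurable set. For straight tubes this is the volume form of a conjecture of Guth and Zahl. In general, it reduces the Kakeya problem for an arbitrary smooth family of curves or submanifolds to the corresponding polynomial Wolff axioms.

## 1. Introduction

### 1.1. Main Results

Guth and Zahl [6] introduced the polynomial Wolff axioms and made two conjectures about them. A collection $\mathbb T$ of $\delta$-tubes in a fixed ball of $\mathbb R^n$ satisfies these axioms up to complexity $E$ if
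$$\#\{T\in\mathbb T:|T\cap S|\ge\lambda|T|\}\le C\,|S|\,\delta^{1-n}\lambda^{-n}$$
for all $\delta\le\lambda\le1$ and all semialgebraic $S$ whose defining polynomials have degrees summing to at most $E$. One conjecture was that direction-separated tubes satisfy the axioms. Katz and Rogers [11] proved this up to a factor $\delta^{-\varepsilon}$, and Binyamini and Salant [1] removed that factor. The other conjecture is the reason the axioms were introduced.

**Conjecture 1.1** (Volume form of [6, Conjecture 1.1]). *For every $n$ there is an $E$ such that any $\delta^{1-n}$ tubes satisfying the axioms up to complexity $E$ have a union of volume at least $c_\varepsilon\delta^\varepsilon$, for every $\varepsilon>0$.*

For $n=3$ this follows from the work of Wang and Zahl [17], and [6] contains a partial result for $n=4$. For direction-separated lines, the Kakeya conjecture in all dimensions follows from a recent manuscript of OpenAI [15]. He and Jian [7] transferred that result to curves satisfying Bourgain's condition, using a lifting of Nadjimzadah [14].

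General families of curves can be compressed into small sets [2], and the expectation is that this happens only for algebraic reasons (see [14]). Guo, Guth, Nadjimzadah, Shen and Zhang [5] confirmed this for Kakeya sets of dimension exactly two, for semialgebraic families in $\mathbb R^3$. We prove it in every dimension and codimension, and for every amount of compression.

Given a finite collection $\mathbb T$ of sets with weights $a_T\ge0$, write
$$a(S,\lambda):=\sum\{a_T:T\in\mathbb T,\ |T\cap S|\ge\lambda|T|\}.$$

**Theorem 1** (Main theorem). *For all $n,E$ there is an $E'$ such that for every $\varepsilon>0$ there are $\eta,\delta_0>0$ with the following property. Let $\delta<\delta_0$. Let $\mathbb T$ be a weighted collection of at most $\delta^{-E}$ semialgebraic subsets of $[0,1]^n$, each of complexity at most $E$ and volume at least $\delta^E$. Suppose that*
$$a(S,\delta^\varepsilon)\le|S|\qquad\text{for every semialgebraic }S\text{ of complexity at most }E'.$$
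*Then*
$$a(U,\delta^\eta)\le\delta^{-\varepsilon}|U|\qquad\text{for every measurable }U.$$

Conjecture 1.1 is the case where $\mathbb T$ consists of straight tubes, $a_T=\delta^{n-1+n\varepsilon}/C$, and $U$ is their union.

The tubes need not be algebraic. Let $\Gamma$ be a family of maps $[0,1]^k\to[0,1]^{n-k}$ that is bounded in $C^r$ for every $r$. Let $\omega:\Gamma\to[0,1]^q$ be any map, which we call the direction. A $\delta$-tube of $\Gamma$ is the vertical $\delta$-neighborhood of a graph. For collections $\mathbb T$ of such tubes with $\delta$-separated directions, consider the inequality
$$\delta^q\,\#\{T\in\mathbb T:|T\cap S|\ge\lambda|T|\}\le C\lambda^{-p}\delta^{-\alpha}|S|\qquad(0<\delta\le\lambda\le1).\tag{1}$$

**Corollary 2.** *Suppose that for some $\alpha,p\geq 0$, inequality (1) holds for all semialgebraic $S$, with $C$ depending on the complexity. Then for every $\alpha'>\alpha$ it holds for all measurable $S$, with $\alpha'$ in place of $\alpha$ and suitable $p$ and $C$. In particular, a set containing a graph from $\Gamma$ in every direction has Hausdorff dimension at least $n-\alpha$.*

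Thus the critical exponent $\alpha$ is the same for semialgebraic and for measurable sets. With the theorem of [1] or [11] as input, Corollary 2 also recovers the Kakeya set conjecture, without using [15] or [17].

**Remark 1.2.** The proof uses compactness and gives no explicit $\eta$. We do not obtain the sharp power of $\lambda$, so we do not prove the $L^{n/(n-1)}$ form of [6, Conjecture 1.1].

### 1.2. Overview

Let $x$ be a typical point of the union. Informally, a *cell* is a semialgebraic set through $x$ in which the union is dense. We show that any two cells lie in a common cell, by induction on the number of coordinates transverse to a base.

Chains of cells sweep out a possibly fractal set. It has a semialgebraic *hull* of bounded complexity, and we must show that it fills this hull. The complexity bound comes from a multiplicity estimate in the manner of Nadel [13] and Ein, Küchle and Lazarsfeld [4].

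We then shorten the cells gradually and compare consecutive hulls. At most scales, the leading coefficient of one coordinate can be frozen at no cost. This is a pigeonholing over scales as in [8], and the resulting picture resembles the planes and grains of [10, 17]. It reduces the problem to two families of cells lying in two transverse families of hyperplanes.

Induction inside the hyperplanes shows that these families define a connection with a nilpotent structure group. The special property of $\mathbb R$ enters in the abelian case. Following an idea of Edgar and Miller [3], we cover a whole ball by sums of dilates of a fractal set. We then use the fact that an almost additive function on a whole ball is almost linear.

### 1.3. AI Disclosure

This paper, including its proofs, was produced by an AI system. It has not been refereed or formally verified.

## 2. Preliminaries

### 2.1. Asymptotic growth

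We work in a sufficiently saturated and strongly homogeneous elementary extension $\mathfrak M$ of $(V_{\omega+\omega},\in,<)$, where $<$ is a well-ordering. The definable closure of any subset of $\mathfrak M$ is then an elementary submodel. Fix a positive infinitesimal $\delta$, and put
$$\lg a:=\operatorname{st}\frac{\log|a|}{\log(1/\delta)}\in[-\infty,\infty].$$
We write $a\lesssim b$, $a\approx b$ and $a\ll b$ for $\lg a\le\lg b$, $\lg a=\lg b$ and $\lg a<\lg b$. A number is *moderate* if $\lg a<\infty$, *bounded* if $a\lesssim1$, a *unit* if $a\approx1$, and *small* if $a\ll1$. *Few* means $\lesssim1$ many.

Let $\mathbb K$ be the moderate numbers modulo those with $\lg a=-\infty$. This is Robinson's field, which is real closed and spherically complete [12]. Let $\mathcal O$ and $\mathfrak m$ be its bounded and small elements, and let $\mathbb F=\mathcal O/\mathfrak m$ be the residue field.

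A *lattice* is a finitely generated $\mathcal O$-submodule of $\mathbb K^d$ of rank $d$. The index $[\Lambda:\Lambda']$ is the ratio of the determinants of bases. By spherical completeness, the unit ball of every non-archimedean norm on $\mathbb K^d$ is a lattice.

### 2.2. Entropy

*Data* are countable subsets of $\mathfrak M$. An element of $\mathbb K$ is identified with its sequence of roundings $\lfloor\delta^{-N}a\rfloor$. We always work over some data containing $\delta$, called the *base*, which is omitted from the notation. The *conjugates* of an object over $B$ are its images under automorphisms fixing the base and $B$.

For a *discrete* datum $b$ (a tuple of moderate integers) and for $x\in\mathbb K^n$, put
$$H(b/B):=\inf\{\lg\#A:b\in A,\ A\text{ is }B\text{-definable}\},\qquad h(x/B):=\lim_{N\to\infty}\big(H(\lfloor\delta^{-N}x\rfloor/B)-nN\big).$$
The first is Hrushovski's coarse dimension [9]. The second is the infimum of $\lg|A|$ over $B$-definable unions $A\ni x$ of $\delta^N$-cubes.

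We say that $B$ *determines* $b$ if $H(b/B)=0$. A point $u\in\mathcal O^n$ is *generic* over $B$ if $h(u/B)=0$. Data are *independent* if conditioning on one does not lower the entropy of any finite part of the other. Rounding a magnitude to a power of 2 has entropy zero, and we do this without comment. All boxes are dyadic. We use the following standard facts.

- **Chain rule.** Both entropies satisfy the chain rule and decrease under conditioning. The usual Shannon inequalities follow.
- **Independent copies.** Any data have a conjugate over $B$ that is independent, over $B$, of any prescribed further data. If two data are independent over $x$ and each determines $b$, then $x$ determines $b$.
- **Change of variables.** If $F$ is a $B$-definable semialgebraic local diffeomorphism at $x$, then $h(F(x)/B)=h(x/B)+\lg\operatorname{Jac}F(x)$.
- **Limits.** Given a sequence of tuples, each with its own $\delta$, an ultralimit of their types is realized in $\mathfrak M$. Conjugacy, values of $\lg$, and lower bounds for entropy pass to the limit. So do upper bounds for $H$, once the definable sets witnessing them are included in the conditioning data.

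Call $u\in\mathcal O^n$ *Zariski generic* over $B$ if every $B$-definable polynomial $f$ has $f(u)\approx$ its largest coefficient. Generic points are Zariski generic, since sublevel sets of polynomials have small volume.

**Lemma 2.1.** *Let $u$ be Zariski generic over $B$. Every $B$-definable semialgebraic function $G$ is smooth on $u+\mathfrak m^n$ and satisfies $\partial^\alpha G\lesssim G(u)$ there. If $G_1,\dots,G_i$ are bounded at $u$, then their Jacobian matrix has a unit $i\times i$ minor if and only if $(G_1(u),\dots,G_i(u))$ is Zariski generic over $B$.*

*Proof.* Definable polynomials keep their signs on $u+\mathfrak m^n$, so every definable semialgebraic set containing $u$ contains this ball. In particular $G$ is smooth there, and $\lg G$ and $\lg\partial_jG$ are constant there. The mean value theorem gives $\delta^s\partial_jG\lesssim G$ for every $s>0$, which proves the bound. The derivations $\partial_j$ therefore descend to residues. The last statement is the Jacobian criterion in characteristic zero. ∎

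### 2.3. Two known estimates

Write $e(s)=e^{2\pi is}$. The van der Corput estimate says that a real polynomial $f$ of degree $D$, with largest nonconstant coefficient $\lambda$, satisfies $|\int_{[0,1]^k}e(f)|\le C\lambda^{-c}$. Here $C,c>0$ depend only on $k$ and $D$.

**Theorem 2.2** (Balog–Szemerédi–Gowers theorem, [16, §5]). *Let $P$ be a precompact open subset of a unimodular locally compact group, with $\|1_{P^{-1}}*1_P\|_2^2\ge|P|^3/L$ for some $L\ge2$. Then there are a symmetric set $\Gamma$ and an element $g$ such that $|P\cap g\Gamma|\ge L^{-C}|P|$ and $|\Gamma^j|\le L^{Cj}|P|$ for all $j\geq1$. The constant $C$ is absolute.*

### 2.4. Notation and definitions

Every lattice has a triangular basis whose diagonal entries are powers of 2, and whose other entries are integer multiples of the diagonal entry in their column. We call such a basis a *code*.

Two codes of one lattice differ by a bounded triangular matrix. Given the first, each successive entry of the second has few possibilities, so the two determine each other. In the same way, if a lattice is invariant under all automorphisms over $B$, then $B$ determines its codes.

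The *norm* of a set $\mathcal X\subset\mathbb K^n$ is the function $N(P)=\sup_{z\in\mathcal X}\lg P(z)$ on polynomials.

**Definition 2.3** (Cell). Data $S$ form a *cell* for $x\in\mathbb K^n$ if $h(x/S)>-\infty$ and $q(x)$ is generic over $S$ for some $S$-definable polynomial map $q:\mathbb K^n\to\mathbb K^n$. We call $q$ a *chart*. The norm $N_S$ of the cell is the norm of the set of conjugates of $x$ over $S$.

A cell $T$ lies *above* $S$, written $S\preceq T$, if $S$ determines $T$. Thus larger cells carry less information. Replacing $T$ by a fine rounding of its chart, we may take it to be discrete.

**Definition 2.4** (Cell over a box). Write $x=(t,z)$. A cell $S$ lies *over* a box $Q$ in the $t$ variables if $t$, normalized by $Q$, is generic over $S$. For a smaller box $Q'\ni t$ we write $S|Q':=(S,Q')$.

**Definition 2.5** (Hull). Let $\mathcal F=(S_j)$ be a finite family of cells for $x$. Let $\mathcal G_j$ be the group of automorphisms over $S_j$, and let $\mathcal G$ be the group they generate. The *hull* of $\mathcal F$ is the norm of the orbit $\mathcal Gx$. Data are *admissible* if every $S_j$ determines them.

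The $S_j$ remain cells when admissible data are added to the base, but the hull may decrease.

## 3. Auxiliary Propositions

Theorem 1 rests on the first two propositions below. The other two are steps in the proof of the second.

**Proposition 3.1** (Hulls). *Let $\mathcal F$ be a family of cells with charts of degree at most $D$. There are $m$ and $R$, depending only on $n$ and $D$, such that the following hold.*

1. *Let a polynomial map be bounded on the orbit. The residues of its values have irreducible Zariski closure. Words of length at most $R$ in the groups $\mathcal G_j$ already give a dense subset.*
2. *The lattice of polynomials of degree at most $m$ that are bounded on the orbit has a code $W$ containing polynomials $p_i\in\mathbb K[x_1,\dots,x_i]$, $1\le i\le n$, such that $p(x)$ is Zariski generic over $W$.*
3. *Put $w_i=1/|\partial_ip_i(x)|$. Then $w_i\partial_i$ preserves the polynomials in $x_1,\dots,x_i$ that are bounded on the orbit.*

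*The same holds for any definable polynomial image of $x$ of finite entropy, with constants depending also on the degree of the map.*

We call $p$ the *chart* of the hull and the $w_i$ its *widths*. The code $W$ is admissible. The *defect* of $\mathcal F$ is
$$d:=-h(p(x)/W)=\sum_i\lg w_i-h(x/W)\ge0.$$
We call $\mathcal F$ *tame* if $d=0$. In that case $W$ is a cell above all the $S_j$.

**Proposition 3.2** (Joins). *Let $x=(t,z)\in\mathbb K^k\times\mathbb K^l$, with $k,l\ge0$. Any two cells over nested boxes in $t$ lie below a common cell.*

We denote this statement, for fixed $l$, all $k$ and all bases, by $(\mathrm J_l)$.

**Proposition 3.3** (Smooth foliations). *Let $x=(t,y,z)\in\mathcal O^k\times\mathcal O\times\mathcal O^l$ have a cell. Let $U$ be determined by a rounding of $y$, and let $f(t,z)\in\mathbb K^l$ be a semialgebraic map definable over $(y,U)$. Assume that:*

- *on $(t,z)+\mathfrak m^{k+l}$, the matrix $\partial_zf$ is invertible, and the velocity $-(\partial_zf)^{-1}\partial_tf$ and all its derivatives are bounded;*
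- *$t$ is generic over $(y,U,f(t,z))$.*

*Assume the same, for some other map, with $t$ and $y$ interchanged. Then for every $r\ll1$ there is a cell over a cube of side $r$ in $(t,y)$.*

**Proposition 3.4** (Crossing boxes). *Assume $(\mathrm J_{l'})$ for $l'\le l$, and let $x=(t,y,z)\in\mathbb K^k\times\mathbb K\times\mathbb K^l$. If $x$ has a cell over $\mathcal O^k\times I$ and a cell over $Q\times\mathcal O$, for some interval $I$ and box $Q$, then it has a cell over $\mathcal O^{k+1}$.*

## 4. Proof of Proposition 3.1

Fix $m$ and $i\le n$. Let $\mathbf e=(e_1,\dots,e_M)$ be a basis of the lattice of polynomials of degree at most $m$ in $x_1,\dots,x_i$ that are bounded on the orbit. Since $x$ has finite entropy, no nonzero polynomial vanishes on the orbit, so this is indeed a lattice and $M=\binom{m+i}{i}$.

Let $z_\sigma\in\mathbb F^M$ be the residue of $\mathbf e(\sigma x)$. These points span $\mathbb F^M$. The lattice is $\mathcal G$-invariant, so $\mathcal G$ acts on $\mathbb F^M$ by semilinear bijections, transitively on the $z_\sigma$. We refer to this as *homogeneity*.

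Call $\sigma,\sigma'$ *neighbors* if $\sigma^{-1}\sigma'$ lies in some $\mathcal G_j$. Let $Z_r(\sigma)$ be the Zariski closure of the points $z_{\sigma'}$ with $\sigma'$ at distance at most $r$ from $\sigma$. Its dimension $d_r$ does not depend on $\sigma$. We have $d_r\le i$, because a relation among any $i+1$ of the $e_j$ can be normalized and reduced.

*Step 1: one cell.* The closure of $\{z_\sigma:\sigma\in\mathcal G_j\}$ is irreducible. Indeed, by homogeneity each of these points lies on exactly one component. This gives an invariant equivalence relation, with finitely many classes, on the realizations of a type over a model. Any two such realizations begin indiscernible sequences with a common tail, so they are equivalent.

*Step 2: bounded depth.* Choose $r\le R:=10^n$ with $d_r=d_{10r}$. Choose $\sigma$ at distance at most $r$ from $1$ so that $z_\sigma$ lies on a top-dimensional component $Z$ of $Z_r(1)$ and on no other component of $Z_{10r}(1)$. For $2r\le s\le9r$ we have $Z_r(1)\subset Z_s(\sigma)\subset Z_{10r}(1)$, so $Z$ is the only component of $Z_s(\sigma)$ through $z_\sigma$. By homogeneity every $\sigma$ has such a component $Z(\sigma)$.

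If $\sigma'$ is a neighbor of $\sigma$, Step 1 gives $z_{\sigma'}\in Z(\sigma)$. Also $Z(\sigma)\subset Z_{2r+1}(\sigma')$, so $Z(\sigma)=Z(\sigma')$. Thus $Z$ contains every $z_\sigma$, which proves (1). By homogeneity, all the $z_\sigma$ are smooth points of $Z$.

*Step 3: a zero estimate.* Let $S$ be one of the cells, with chart $q$. Apply the construction above to $S$ alone, with all $n$ variables and degree $\max(m,D)$. It gives an irreducible variety of dimension $n$. By homogeneity, the residues $\bar q$ are local coordinates on it at the point corresponding to $x$.

Let $\deg P\le m$ and $N_S(P)=0$. Counting dimensions gives a relation $F(q,P)=0$ of degree at most $Cm$ in $q$, where $C=C(n,D)$. Normalize it, reduce it, and cancel powers of $\bar P$. We find that $\bar P$ divides a nonzero polynomial in $\bar q$ of degree at most $Cm$. So $\bar P$ vanishes to order at most $Cm$ at that point.

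*Step 4: multiplicities.* We claim that for neighbors $\sigma,\sigma'$ and every nonzero linear form $s$, the orders of vanishing on $Z$ satisfy
$$\operatorname{ord}_{z_{\sigma'}}s\ge\operatorname{ord}_{z_\sigma}s-Cm.$$
By saturation and homogeneity we may assume that $z_{\sigma'}$ is a generic point of $Z$ over a finitely generated field of definition $\mathbb F_0$.

Apply a derivation of $\mathbb F/\mathbb F_0$ to the coefficients of $s$. This lowers the order at any point by at most one. Local coordinates of $z_{\sigma'}$ are algebraically independent over $\mathbb F_0$, so their derivatives can be prescribed freely. Hence some derivation lowers a positive order at $z_{\sigma'}$ by exactly one. After $\operatorname{ord}_{z_{\sigma'}}s$ steps we reach a form that does not vanish at $z_{\sigma'}$. Step 3, applied to the cell joining $\sigma$ and $\sigma'$, shows that its order at $z_\sigma$ is at most $Cm$. This proves the claim.

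*Step 5: conclusion.* A linear form vanishing to order greater than $RCm$ at $z_1$ vanishes on a dense subset of $Z$, so it is zero. Therefore
$$\binom{m+i}{i}\le\binom{RCm+\dim Z}{\dim Z}.$$
For $m$ large in terms of $n$ and $D$, this forces $\dim Z=i$. Order the monomials so that those in fewer variables come first. A code $W$ then contains $p_1,\dots,p_n$ with algebraically independent residues on the orbit.

By (1) and saturation, some point of the orbit attains the norm of every $W$-definable polynomial. Replacing $W$ by a conjugate, we may take this point to be $x$. This proves (2).

For (3), evaluate a bounded $P\in\mathbb K[x_1,\dots,x_i]$ at a point of the orbit chosen in the same way over $(W,P)$. There $\partial_iP=(\partial P/\partial p_i)\,\partial_ip_i$, and the first factor is bounded by Lemma 2.1. The proof for polynomial images is identical. ∎

### 4.1. Consequences

By (3), a smaller hull has smaller widths. By (3) and Taylor's formula, a polynomial in $x_1,\dots,x_i$ that is bounded on the orbit stays bounded when $x_i$ is moved by $w_i\mathcal O$.

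**Lemma 4.1.** *Let $N'\le N$ be hulls. If $n$ polynomials that are bounded for $N$ have algebraically independent residues for $N'$, then $N'=N$.*

*Proof.* The residue ring of $N$ is a domain of transcendence degree $n$. It maps to the residue ring of $N'$ with image of transcendence degree $n$, so the map is injective. ∎

**Lemma 4.2.** *Let $S$ be a cell with chart $q$. In (2) and (3) we add to $S$ data that it determines.*

1. *If $S$ determines $U$, then $(S,U)$ is a cell with the same norm. Hence $S\preceq T$ implies $N_S\le N_T$.*
2. *If $F:\mathbb K^n\to\mathbb K^i$ is an $S$-definable polynomial map of rank $i$ at $x$, then $S$ is a cell for $F(x)$, with a triangular chart of bounded degree. The entropy $h(F(x)/S)$ is $\lg$ of the largest $i\times i$ minor of $\partial F/\partial q$. In particular, the widths of $S$ satisfy $\lg w_i=h(x_i/S,x_1,\dots,x_{i-1})$.*
3. *We have $x_i=g(x_1,\dots,x_{i-1})+w_iu$, where $g$ is semialgebraic and $S$-definable, and $u$ is generic over $(S,x_1,\dots,x_{i-1})$.*
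4. *For every polynomial $P$, the norm $N_S(P)$ equals $\max_\alpha\lg\partial_q^\alpha P(x)$. It also equals the supremum of $\lg P$ on the ball $q(x)+\mathfrak m^n$ of the chart.*
5. *For large $N$, the point $x$ is generic over $S$ in its $\delta^N$-cube.*

*Proof.* Part (1) follows from Lemma 4.1.

For (2), apply Proposition 3.1 to $F(x)$ over the base $S$. By Lemma 2.1 the matrix $\partial(p\circ F)/\partial q$ has a unit minor, so $p(F(x))$ is generic. The entropy formula follows by change of variables.

For (3), write $x_i=\varphi(x_1,\dots,x_{i-1},p_i(x))$. By Lemma 2.1, the last derivative of $\varphi$ stays within a factor 2 of its value on an interval of length $\approx1$. Define $g$ by rounding $p_i(x)$ at that scale.

For (4), expand $P$ in a code for $N_S$. Lemma 2.1 gives the upper bounds. Step 3 gives a derivative of size $N_S(P)$, and then Taylor's formula gives the lower bound for the supremum.

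For (5), adding generic noise of size $\delta^N$ to $x$ leaves $q$ bounded and the size of its Jacobian unchanged. So it does not increase $h(x/S)$. ∎

By (2), the restriction $S|Q'$ of Definition 2.4 is a cell over $Q'$. By (5), this is true for any cell if $Q'$ is a small enough cube.

**Lemma 4.3.** *Let $x=(t,y,z)$, with $y\in\mathbb K$. Let $S$ be a cell over $\mathcal O^k$ on which $y$ agrees with an $S$-definable polynomial $g(t)$ up to the $y$-width. If a hull $N\ge N_S$ has $y$-width $w$, then $N(y-g(t))\le\lg w$.*

*Proof.* Work in the variables $(t,y)$, and let $u$ be generic. The norm of the conjugates of $(t,y+wu)$ over $S$ is the Gauss norm in $t$ and $(y-g(t))/w$. It is at most $N$. The polynomials $t$ and $p_{k+1}$ have independent residues for it, since $\partial_yp_{k+1}(x)\approx1/w$. Apply Lemma 4.1. ∎

**Lemma 4.4.** *Let $S\preceq S'$ be cells over the same box, and let $Q'$ be a smaller box. If $T$ lies above $S$ and above $S'|Q'$, then $T$ lies above $S'$.*

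*Proof.* We have $H(T/S')=H(Q'/S')-H(Q'/S',T)\le H(Q'/S')-H(Q'/S)=0$. ∎

## 5. Proof of Proposition 3.3

Let $G$ be a simply connected nilpotent Lie group, identified with its Lie algebra $\mathbb K^d$ in a rational basis adapted to the lower central series. Fix $\rho\ll1$. Then $\mathcal O^d$ is a subgroup, and $\rho\mathcal O^d$ is normal in it.

A *configuration* consists of the following, with $a$, $b$ and $g$ taken modulo $\rho$:

- points $t\in[0,1]^k$ and $y\in[0,1]$ on a grid of mesh $\delta^N\lesssim\rho^4$;
- polynomial maps $a:\mathbb K^k\to G$ and $b:\mathbb K\to G$ with bounded coefficients, where $y$ determines $a$ and $t$ determines $b$;
- an element $g\in\mathcal O^d$.

We require that $t$ has full entropy over the *row* $(y,a,a(t)^{-1}g)$, and that $y$ has full entropy over the *column* $(t,b,b(y)^{-1}g)$. An extension of the base is *allowed* if it preserves these requirements. An allowed extension for a quotient configuration becomes allowed for the original one when we take an independent copy of it over the quotient.

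**Lemma 5.1.** *Over some allowed extension there are a definable polynomial map $s(t,y)$ with bounded coefficients and a definable Lie sublattice $\rho\mathcal O^d\subset\Lambda\subset\mathcal O^d$ such that*
$$s(t,y)^{-1}g\in\Lambda\qquad\text{and}\qquad H(g/t,y)=\lg[\Lambda:\rho\mathcal O^d].$$

### 5.1. The abelian case

We prove the lemma for an additive group $\Lambda_1/\Lambda_0$, where $\rho\mathcal O^d\subset\Lambda_0\subset\Lambda_1\subset\mathcal O^d$ are lattices.

Call a definable lattice $\Lambda\supset\Lambda_0$ *full* if
$$H(g/t,y)-H(g\bmod\Lambda/t,y)=\lg[\Lambda:\Lambda_0].$$
Such a lattice lies in $\Lambda_1$. The norms of an increasing sequence of full lattices converge to the norm of a full lattice. So, after countably many extensions independent of the configuration, we have a full $\Lambda$ that no further independent extension can enlarge.

Reduce modulo $\Lambda$, choose coordinates in which $\Lambda=\mathcal O^d$, and round to integers. The coefficients of $a$ and $b$ are now $\lesssim1/\rho$. It suffices to find one polynomial $s$ such that $a-s(\cdot,y)$ and $b-s(t,\cdot)$ are constant modulo $\mathcal O^d$. Then $g-s(t,y)$ is determined by both the row and the column, so we can add it to the base and to $s$.

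*Step 1: frequencies.* By overspill, choose an internal set $\Omega$ of conjugates of the configuration whose size, projections and fibers have the orders of magnitude given by the entropies. Let $\mathcal T$ and $\mathcal Y$ be its sets of pairs $(t,b_t)$ and $(y,a_y)$, with uniform probability measures. Let $U_y$ and $V_t$ be the corresponding sets of rounded values of $g-a_y(t)$ and $g-b_t(y)$. Their sizes are $\lesssim\mathsf m$, where $\lg\mathsf m=H(g/t,y)$.

Put $\Phi(t,y)=a_y(t)-b_t(y)$. On average over $(t,y)$, there are $\gtrsim\mathsf m$ pairs $(u,v)\in U_y\times V_t$ with $u+\Phi(t,y)=v+O(1)$. Let $M(\xi)$ be the operator norm of the kernel $e(\xi\cdot\Phi(t,y))$, and put
$$d\mu=\mathsf m^{-1}\,\mathbb E_y|\widehat{1_{U_y}}(\xi)|^2\,d\xi\qquad\text{on }[-\tfrac12,\tfrac12]^d.$$
Count the pairs with a majorant whose Fourier transform is supported in this cube. Cauchy–Schwarz and Plancherel give $\int M^2d\mu\gtrsim1$. The mass of $\mu$ is $\approx1$, and we normalize it to be $1$. We claim:
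$$\text{for every }\kappa>0\text{ there is }\kappa'>0\text{ such that all slabs of width }\delta^\kappa\text{ have measure at most }\delta^{\kappa'}.\tag{2}$$

Otherwise some such slab, with unit normal $\theta$, has measure $\gtrsim1$. Majorize it by a function with Fourier support in the dual tube. It follows that for a fraction $\gtrsim1$ of the pairs $(y,u)$, the tube of length $\delta^{-\kappa}$ and direction $\theta$ around $u$ contains $\gtrsim\delta^{-\kappa}$ points of $U_y$. Take such a pair of maximal entropy over $(\Omega,\theta)$, and move it to our row by an automorphism. Then make $(\Omega,\theta)$ independent of $t$ over the row. Over this independent extension the lattice $\mathcal O^d+\delta^{-\kappa}\theta\mathcal O$ is full, a contradiction.

We have $M(\xi)^4\le\mathbb E_{y,y_0}|\mathbb E_te(\xi\cdot(\Phi(t,y)-\Phi(t,y_0)))|^2$. So we can fix $y_0$ such that the inner average is $\gtrsim1$ on a set of pairs $(\xi,y)$ of measure $\gtrsim1$. Let $D$ bound the degrees, and let $\mathbf m(t)$ be the vector of nonconstant monomials of degree at most $D$. Write
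$$a_y(t)-a_{y_0}(t)=\text{const}+P(y)\mathbf m(t),\qquad b_t(y)-b_t(y_0)=\sum_{j=1}^Dq_j(t)(y-y_0)^j.$$
For $c\in\mathbb R^D$ and $\alpha\in(\mathbb R^d)^D$, write $c\alpha=(c_j\alpha_j)_j$. Identify $\xi$ with $(\xi,\dots,\xi)$, and put $\bar y=((y-y_0)^j)_j$. Our pairs satisfy
$$|F(\bar y\xi,\xi P(y))|\gtrsim1,\qquad\text{where}\quad F(\alpha,\theta):=\mathbb E_t\,e\Big(\theta\cdot\mathbf m(t)-\sum_j\alpha_j\cdot q_j(t)\Big).$$

*Step 2: an almost additive function.* Say that an internal function *takes few values* if its range is covered by few unit balls. We construct a function $\psi$, on a large box in $(\mathbb R^d)^D$, with two properties:

- $\psi(\alpha+\alpha')-\psi(\alpha)-\psi(\alpha')$ takes few values;
- $\xi P(y)-\psi(\bar y\xi)$ takes few values on a set of pairs $(\xi,y)$ of measure $\gtrsim1$.

Discretize $\alpha$ at scale $\rho^2$ and $\theta$ at scale $1$. Restrict to $\alpha\lesssim1$ and $\theta\lesssim1/\rho$, and put $\mathcal N=\rho^{-2dD}$. For fixed $\alpha$, the van der Corput estimate and Bessel's inequality show that only few $\theta$ have $|F|\gtrsim1$. So a superlevel set of $|F|$ at a height $\gtrsim1$ has $\lesssim\mathcal N$ elements.

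Let $\nu_J$ be the law of an alternating sum of $2J$ independent samples of $(\bar y\xi,\xi P(y))$, taken from our set of pairs. By Hölder's inequality, $\int|F|\,d\nu_J\gtrsim1$.

On the other hand, by (2) and the van der Corput estimate, the unrestricted law of $\bar y\xi$ has a small Fourier transform at frequencies between $\delta^{-2\kappa}$ and $\rho^{-3}$. So for $J$ large in terms of $\kappa$, the atoms of the $\alpha$-marginal of $\nu_J$ are $\lesssim\delta^{-2dD\kappa}/\mathcal N$. By overspill there is an infinite $J$ for which these atoms are $\lesssim1/\mathcal N$, while still $\int|F|\,d\nu_{2J}\gtrsim1$. Then
$$\|\nu_J*\nu_J\|_2^2\approx\|\nu_J\|_2^2\approx1/\mathcal N.$$

Apply Theorem 2.2 to a superlevel set of $\nu_J$. We get a symmetric set $\Gamma$, whose iterated sumsets have size $\lesssim\mathcal N$, and a translate of which has $\nu_J$-mass $\gtrsim1$. Its $\alpha$-projection has $\gtrsim\mathcal N$ elements in a bounded region. Hence few translates of this projection cover our box, and each iterated sumset of $\Gamma$ has few points above each $\alpha$.

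Define $\psi$ by choosing, above each $\alpha$, a point in the corresponding translates of $\Gamma$. This gives the first property. Fixing all but one of the $2J$ samples gives the second.

*Step 3: finitely many functions.* By Hölder's inequality and (2), there are $\xi_1,\dots,\xi_d$ with unit determinant and a set $\Xi$ with $\mu(\Xi)\gtrsim1$, such that the following holds. For each $\xi\in\Xi$, a fraction $\gtrsim1$ of the $y$ form pairs as in Step 2 with all of $\xi,\xi_1,\dots,\xi_d$.

Write $\xi=\sum\lambda_i\xi_i$, with $\lambda_i$ bounded. The function
$$Y\longmapsto\psi(Y\xi)-\sum_i\lambda_i\psi(Y\xi_i)\tag{3}$$
takes few values on the corresponding points $Y=\bar y$. Sums of $D$ such points fill a subset of $[-D,D]^D$ of density $\gtrsim1$, and few translates of that subset cover the box. By almost additivity, (3) takes few values on the whole box.

Fix $\kappa>0$, and let $\mu'$ be the normalized restriction of $\mu$ to $\Xi$. By (2), the average over $c\in[0,1]^D$ of $|\widehat{\mu'}(\sum_j c_j\zeta_j)|^2$ is small, uniformly for $|\zeta|\ge\delta^{-2\kappa}$. So there are finitely many $c^1,\dots,c^J$ such that the product of these $J$ squares has small integral over $\delta^{-2\kappa}\le|\zeta|\le\rho^{-3}$. By Fourier inversion, $\sum_jc^j(\Xi-\Xi)$ is $\rho^2$-dense in the ball $B$ of radius $\delta^{3\kappa}$ about the origin.

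Let $f_j(Y)$ enumerate the finitely many functions $\psi(Yc^{j'}\xi_i)$. By (3), for **every** $\alpha\in B$ there are bounded coefficients $\varphi_j(\alpha)$, chosen internally, such that
$$Y\longmapsto\psi(Y\alpha)-\sum_j\varphi_j(\alpha)f_j(Y)\quad\text{takes few values.}$$

*Step 4: linearity.* The bounded vectors $\varphi$ for which $\sum\varphi_jf_j$ takes few values form the unit ball of a norm, hence a lattice. This lattice contains $\varphi(\alpha+\alpha')-\varphi(\alpha)-\varphi(\alpha')$ whenever the three points lie in $B$. In a basis of the lattice, the additive error of $\varphi$ is therefore bounded everywhere. The bound is uniform, because $\varphi$ is internal.

Now we use the Hyers–Ulam argument. Let $\phi$ have finite supremum on $[0,1]$ and additive error at most $L$. Then $\phi_0(s)=\phi(s)-s\phi(1)$ satisfies $2\phi_0(s)=\phi_0(2s\bmod1)+O(L)$, so $\sup|\phi_0|=O(L)$. Applying this on the coordinate axes shows that $\varphi$ is linear modulo the lattice.

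Let $\chi(s)$, for $s\in[0,1]$, be the restriction of $\psi$ to a coordinate radius of $B$. We have shown that for each $c$, the function $s\mapsto\chi(cs)-c\chi(s)$ takes few values. Interchange $c$ and $s$, and pigeonhole. On a set of $(c,s)$ of density $\gtrsim1$ we get
$$s\chi(c)-c\chi(s)=A_1(c)+A_2(s)+O(1)$$
for some functions $A_1,A_2$. Subtract the identities for two values $c,c'$ with $c-c'\approx1$. This shows that $\chi$ is affine, up to a bounded error, on a set of density $\gtrsim1$.

By almost additivity, $\psi$ minus a linear map takes few values on $B$, and $\lesssim\delta^{-3dD\kappa}$ values on the whole box. Since $\kappa$ is arbitrary, overspill gives a linear map $L$ such that $\psi-L$ takes few values.

*Step 5: conclusion.* The function $\xi P(y)-L(\bar y\xi)$ is now constant, up to $O(1)$, on a set of pairs of measure $\gtrsim1$. Using $d$ frequencies with unit determinant, we see that $P(y)$ is a polynomial modulo $\mathcal O$ on a fraction $\gtrsim1$ of $\mathcal Y$. As in Step 1, after an independent extension this holds for our $y$. Subtracting a polynomial in $(t,y)$, we may assume that $a=0$.

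Repeat Step 1. Since $a=0$, we may enlarge $\mathcal Y$ to the entire grid, and we bound $M(\xi)^4$ with the roles of $t$ and $y$ interchanged. We obtain $t_0$ such that $|\int_0^1e(\xi\cdot(b_t-b_{t_0}))\,dy|\gtrsim1$ on a set of $(\xi,t)$ of measure $\gtrsim1$. By the van der Corput estimate and (2), $b_t-b_{t_0}$ is constant modulo $\mathcal O^d$ for a fraction $\gtrsim1$ of the $t$. After another independent extension we subtract $b_{t_0}(y)$, which is constant on rows.

The polynomials we subtracted take values in $\Lambda_1$ on sets of density $\gtrsim1$, so their coefficients lie in $\Lambda_1$. ∎

### 5.2. The nilpotent case

We induct on the nilpotency class. First pass to an allowed extension that minimizes $\mathsf e:=H(g/t,y)$.

Let $Z$ be the last nontrivial term of the lower central series, and apply the lemma to $G/Z$. Divide by a lift of the resulting polynomial, and normalize so that $a(0)=b(0)=1$. Then $g$ lies in a Lie lattice $\Lambda_1\supset Z\cap\mathcal O^d$ and has full entropy in it modulo $Z$. The maps $a$ and $b$ have coefficients in $\Lambda_1$, by the genericity of $t$ and $y$. Put $\Lambda_0=[\Lambda_1,\Lambda_1]+\rho\mathcal O^d$. We claim that
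$$\mathsf e=H(g\Lambda_0/t,y)+\lg[\Lambda_0:\rho\mathcal O^d].\tag{4}$$
Given (4), the abelian case for $\Lambda_1/\Lambda_0$ completes the proof.

Let $g'$ be an independent copy of $g$ over $(t,y,a,b)$. The element $g^{-1}g'$ is determined by the two rows, and also by the two columns, so it is an allowed extension. By minimality it is independent of $g$ over $(t,y)$. Hence $H(g^{-1}g'/t,y)=\mathsf e$.

From now on we work over $(t,y,a,b)$. By overspill, some internal set of conjugates of $g$, of size $\approx\delta^{-\mathsf e}$, has multiplicative energy $\approx\delta^{-3\mathsf e}$. Apply Theorem 2.2 to its $\rho$-neighborhood. We get a subset $P$, of size $\approx\delta^{-\mathsf e}$, such that each product set $(P^{-1}P)^j$ has $\lesssim\delta^{-\mathsf e}$ elements at resolution $\rho$.

Take independent elements $g_*,g_0,\dots,g_{2d}$ of maximal entropy in $P$. Put $k_i=g_*^{-1}g_i$ and $c=\prod_{i=1}^d[k_{2i-1},k_{2i}]$. The element $c$ depends only on the $k_i$ modulo $Z$, where they are generic.

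Consider the differential of this product map in the odd variables, at the point where they are trivial and the even variables form a basis of $\Lambda_1$. It maps onto $[\Lambda_1,\Lambda_1]$. So $c$ has full entropy in $\Lambda_0/\rho\mathcal O^d$. The element $k_0c$ therefore has entropy at least the right side of (4). It lies in a product set of $P^{-1}P$, so its entropy is at most $\mathsf e$. The reverse inequality in (4) is trivial. ∎

### 5.3. Deduction of Proposition 3.3

Add to the base the cube of side $r$ containing $x$. Since the velocities are bounded, $t$ and $y$ remain generic, within this cube, along their leaves. Rescale $t$ and $y$ to the unit cube, and translate $z$ so that $z\lesssim r$. Let $\rho=r^J$, with $J$ large.

Modulo $\rho$, the velocity fields are now bounded combinations of the fields $rz^\alpha\partial_{z_i}$ with $|\alpha|<J$. Their coefficients are polynomials in $t$ for the first foliation, and in $y$ for the second. On the ring $(\mathcal O/\rho)[z]$, any product of $J$ such derivations vanishes. So if $G$ is the free nilpotent group of class $J$ on these generators, its bounded elements act on $(\mathcal O/\rho)^l$.

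Integrating along rays gives polynomial maps $a$ and $b$ into $G$, determined by roundings of $y$ and $t$ respectively. Modulo $\rho$, the points $a(t)^{-1}z$ and $b(y)^{-1}z$ are determined by the respective leaves.

Choose $g\in G$ generic over everything, and add $z_*=g^{-1}z\bmod\rho$ to the base. The element $a(t)^{-1}g$ is also generic over everything, and together with the leaf it determines $z_*$. So $t$ has full entropy over the row. The same holds for $y$ and the column, and we have a configuration.

By Lemma 5.1, the element $s(t,y)^{-1}g$ is independent of $(t,y)$. Hence $z\equiv s_*(t,y)\pmod\rho$ for a polynomial $s_*$ with bounded coefficients, over which $(t,y)$ has full entropy on the grid.

By Lemma 4.2(5), $x$ is generic in its cube of side $\rho$ if $J$ is large. Replace $s_*$ by a conjugate over that cube which is independent of $x$. Then $(t,y,(z-s_*(t,y))/\rho)$ is the chart of the required cell. ∎

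## 6. Comparing Hulls at Different Scales

In this section we assume $(\mathrm J_{l'})$ for all $l'\le l$.

### 6.1. A criterion for tameness

**Lemma 6.1.** *Let $S$ be a cell for both $x$ and $x'$, with the same norm, and let $h(x)=h(x')$. Let $T\succeq S$ be a cell for $x$ that is determined by $x$. Then $T$ is a cell for $x'$, with the same norm.*

*Proof.* By Lemma 4.2(1), every polynomial determined by $S$ has the same size at $x$ and $x'$. This applies to the chart $q$ of $T$ and to its Jacobian. Moreover,
$$h(x'/T)\ge h(x')-H(T)=h(x)-H(T)=h(x/T).$$
So $q(x')$ is generic over $T$. The first observation, applied to codes for the two norms of $T$, shows that these norms agree. ∎

Let $\beta:\mathbb K^n\to\mathbb K^{n'}$ be a definable polynomial map that is bounded at $x$, with $n-n'\le l$. A *sheet* is a cell over which $\beta(x)$ is generic. Completing $\beta$ to a system of coordinates, we see from our assumption that any two sheets lie below a third. Applying this to a sheet and an independent copy of it over $x$, we see that every sheet lies below one determined by $x$.

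**Lemma 6.2.** *Let the points $x_i$ be the vertices of a connected graph, and let them have the same entropy. Suppose that each edge carries data which form a cell for both endpoints, with the same norm, and which lie below a sheet for each endpoint. Let $p:\mathbb K^n\to\mathbb K^n$ be a definable polynomial map such that the $p(x_i)$ are bounded and have Zariski dense residues. Then every $p(x_i)$ is generic.*

*Proof.* To a sheet for $x_i$ associate the Zariski closure of the residues of $p$ on it. These varieties are irreducible, and they increase along $\preceq$. So there is a largest one, $Z_i$.

Given an edge from $i$ to $j$, choose a sheet for $x_i$ that realizes $Z_i$, lies above the edge, and is determined by $x_i$. By Lemma 6.1 it is a sheet for $x_j$ with the same norm. Hence $Z_i\subset Z_j$.

All the $Z_i$ are therefore equal. They contain every residue, so they equal $\mathbb F^n$. By Lemma 2.1, $p$ is a chart of a sheet for $x_i$. ∎

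**Corollary 6.3.** *Let $W$ be the code of the hull of $\mathcal F$. If, over $W$, every member of $\mathcal F$ lies below a sheet, then $\mathcal F$ is tame.*

*Proof.* Apply Lemma 6.2 over $W$ to the points $\sigma x$, with the edges $\sigma S_j$. The hypotheses transfer from $x$ to $\sigma x$, because $W$ and $\sigma W$ determine each other. ∎

### 6.2. One step

Let $x=(t,y,z)\in\mathbb K^k\times\mathbb K\times\mathbb K^l$, with $k\ge1$, so that $n=k+1+l$. Fix $k'\ge0$ such that the first $k+k'$ coordinates of $x$ are bounded. Let $Q_r$ be the cube of side $r$ containing these coordinates. For a family $\mathcal F$ of at most three cells, let $\mathcal F_r$ be the same family with $Q_r$ added to the base.

We call $\mathcal F$ *graded* on a range of scales if, for $r$ in that range:

- the members of $\mathcal F_r$ are cells over nested boxes in $t$, the largest being a cube of side $r$;
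- the $y$-width of the hull of $\mathcal F_r$ has the same size $w(r)$ over every admissible extension of the base.

At each scale we first add to the base the first $k+1$ coordinates $\beta$ of a chart of the hull. We then form the hull again. By the second condition, its chart can be taken to begin with $\beta$.

Let $x^\flat$ be $x$ without its last coordinate, and let $p^\flat=(p_1,\dots,p_{n-1})$. The assumption $(\mathrm J_l)$ applies to $x^\flat$, with boxes in $t$. So the proof of Corollary 6.3 shows that
$$p^\flat(x)\text{ is generic over }W.\tag{5}$$

In a *step* from $r$ to $r'\le r$, we add to the base $W$, $Q_{r'}$, and any data admissible for $\mathcal F_{r'}$. Primes refer to the new hull. Put
$$\rho_i=w_i'/w_i,\qquad\rho=\prod_i\rho_i,\qquad\ell=-\lg\rho,\qquad\gamma=-\sum_{i\le k+1}\lg\rho_i.$$
We call $\ell$ the *length* of the step. The lengths of consecutive steps that stay above a fixed scale have a bounded sum.

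If $\rho_n\approx1$, put $\Delta=0$. Otherwise take $u$ generic over everything, and let $\tilde x$ be the point near $x$ with
$$\xi:=p(\tilde x)=p(x)+(\rho^2u_1,\dots,\rho^2u_{n-1},\rho_nu_n).$$
In this case put $\Delta=-h(\xi/W)$, computed over the old base.

**Lemma 6.4.** *We have $d\le d'+\Delta$ and $0\le\Delta\le\ell$. If $\rho_n\ll1$, then the new base and $W'$ determine a cell for $\xi$, with a chart of bounded degree.*

*Proof.* If $\rho_n\approx1$, then (5) gives $d=\lg w_n-h(x_n/W,x^\flat)\le d'$.

Otherwise, let $B$ consist of the new base and $W'$. Let $q$ be the chart of the new hull of the point $p(x)$. Its widths are the $\rho_i$. The matrix $\partial p/\partial q$ is bounded and triangular, with diagonal entries $\approx\rho_i$. So, as in Proposition 3.1(3), the operators $\rho\partial_i$ and $\rho_n\partial_n$ preserve bounded polynomials. Hence $q(\xi)$ is bounded.

Since $u$ is generic, $\operatorname{Jac}q(\xi)\gtrsim1/\rho$. By (5) at scale $r'$, we have $h(\xi/B)\ge\lg\rho$. Therefore $q(\xi)$ is generic and $h(\xi/B)=-\ell$. In particular $\Delta\le\ell$. Finally, the data processing inequality gives
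$$\ell-\Delta=h(\xi/W)-h(\xi/B)\le h(x/W)-h(x/B)=\ell-d+d'.\qquad∎$$

We bound $\Delta$ by the following *blow-up*. Consider a sequence of steps, for families of uniformly bounded degree, with $\Delta\ge\varepsilon\ell>0$.

For the $\nu$-th step, choose finitely many paths in $\mathcal G$ of length at most $R$, starting at $1$. We choose them so that every polynomial of degree at most $\nu$ vanishing at the residues of $W(\sigma x)$ along these paths vanishes at all residues of the orbit. For each fixed degree, a bounded number of paths suffices.

For $i>k+1$, let $p_i^*$ be an integer combination of the members of $W$ in $x_1,\dots,x_i$ such that $\partial_ip_i^*(\sigma x)\approx1/w_i$ at all the chosen $\sigma$. Keep $\beta$ as the first $k+1$ coordinates of $p^*$, and put
$$\xi_\sigma:=p^*(\sigma\tilde x).$$
Pass to a limit in which $\rho$ plays the role of $\delta$. This produces a connected graph of points $\xi_\sigma\in\mathcal O^n$, whose edges are limits of the data $\sigma S_j$. Sheets are defined by the first $k+1$ coordinates.

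**Lemma 6.5.** *In the blow-up, the edges are cells, and some edge does not lie below a sheet for one of its endpoints.*

*Proof.* By Lemma 2.1, the transition map from $\sigma p$ to $p^*$ has bounded derivatives near $\sigma x$. It is triangular with unit diagonal. This has two consequences.

First, $h(\xi_\sigma/W,\sigma B)=h(\xi/W,B)$ for any data $B$. In particular, all vertices have entropy $-\Delta$ over $W$. This entropy is already attained at resolution $\rho^3$, so it passes to the limit once we keep a witnessing set in the base.

Second, $\xi_\sigma$ equals $p^*(\sigma x)$ plus generic noise of the same shape as before. By Lemma 4.2(2), each edge is a cell for both of its endpoints, with the same norm. Because of the noise, bounded polynomials of a given degree have coefficients $\lesssim\rho^{-C}$, so the charts pass to the limit. The equality of norms passes to the limit as well. To see this, include a code for each degree, together with conjugates of each endpoint at which its evaluation matrix has unit determinant.

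In the same way, Zariski density of the residues of the $\xi_\sigma$ is witnessed by unit determinants, and it passes to the limit. If every edge were below a sheet for both endpoints, Lemma 6.2 would give $h(\xi_\sigma)=0$. But $h(\xi_\sigma)\le-\varepsilon$. ∎

The first consequence also shows that any further cells for $\xi$ of bounded degree, and entropy bounds for them, can be carried to every vertex of the blow-up.

**Lemma 6.6.** *For every $\varepsilon>0$ we have $\Delta\le\varepsilon\ell+C_\varepsilon\gamma$, where $C_\varepsilon$ depends only on $\varepsilon$, $n$ and the degrees of the charts.*

*Proof.* Otherwise there is a sequence of steps with $\Delta>\varepsilon\ell$ and $\gamma/\ell\to0$. Over the cell of Lemma 6.4, the first $k+1$ coordinates of $\xi$ have entropy at least $-\gamma$. This cell is determined by $Q_{r'}$ together with any $S_j$, so its entropy over $S_j$ is at most $n\gamma$. In the blow-up it becomes a sheet above all the edges at each vertex. This contradicts Lemma 6.5. ∎

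**Lemma 6.7** (Closing). *Let $\mathcal F$ be graded for $\lg r$ near $0$, with $\lg w(r)\to\lg w(1)$ as $\lg r\to0$. Suppose that for $r'\ll r\le1$ in this range, and over every base admissible for $\mathcal F_r$, some cell lies above all members of $\mathcal F_{r'}$. Then $\mathcal F_1$ is tame.*

*Proof.* Take steps through the scales $\delta^{i\kappa}$, each time adding to the base the cell $T$ given by the hypothesis. The new hull is at most $N_T$, so $\sum\lg w_j'\le h(x/W,T)\le h(x/W)$. That is, $d_i\le\ell_i$.

The lengths have sum at most some $C$, so $d_i\le\varepsilon$ for some $i\le C/\varepsilon$. Apply Lemmas 6.4 and 6.6 to the preceding steps. Their total $\gamma$ tends to $0$ with $\kappa$. Hence $d_0\le(C+1)\varepsilon$, and $\varepsilon$ is arbitrary. ∎

## 7. Proof of Proposition 3.4

If $l=0$, then $h(t,y)\ge h(t/y)+h(y/t)=0$. So let $l\ge1$, and call the two cells $X$ and $Y$. By restricting them, we may assume that $I$ and $Q$ have the same small side $r_0$. Then $\mathcal F=(X,Y)$ is graded for $r\ge r_0$, with $k'=1$ and $w(r)=r$. By Lemma 6.7 and $(\mathrm J_l)$, it is enough to show that the hypotheses give a cell over $Q_r$ for every $r\ll1$.

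Fix $\varepsilon>0$. Let $\mu$ be the supremum of $h(z/S,t,y)$ over all cells $S$. After decreasing $r_0$ and using $(\mathrm J_l)$, we may enlarge $X$ and $Y$, over the same boxes, so that this quantity is at least $\mu-\varepsilon$ for both.

Call $r$ *good* if $\mathcal F_r$ is tame over every admissible base. By Corollary 6.3, $r_0$ is good. We show that all $r\ll\delta^{2\varepsilon}$ are good, which suffices.

Suppose not, and let $r_*\ll\delta^{2\varepsilon}$ be the infimum, in order of magnitude, of the scales that are not good. Take $r\gg r_*$, with $\lg r$ close to $\lg r_*$. Let $W$ be the code of the hull of $\mathcal F_r$, together with $Q_r$, and write $p(x)=(\tilde t,\tilde y,\tilde z)$.

**Claim 7.1.** *For a suitable such $r$, there is a polynomial map $f:\mathbb K^n\to\mathbb K^l$, determined by $(W,I)$, that is bounded on $X$ and satisfies $\lg\det\partial_zf(x)\ge-\mu-\varepsilon$. The same holds for $Y$ and $(W,Q)$.*

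*Proof.* Let $N$ be the supremum of the norms of the conjugates of $X$ over $(W,I)$. Here $X$ is the full cell, not its restriction to $Q_r$. For each degree, choose finitely many points of these conjugates that realize $N$ on polynomials of that degree.

Pass to a limit as $\lg r\to\lg r_*$, keeping $\delta$, $x$ and $X$ fixed. Lemmas 6.4 and 6.6, applied to a step down to a good scale, show that the defect of $\mathcal F_r$ tends to $0$. So in the limit $(W,I)$ is a cell, over a box contained in $\mathcal O^k\times I$.

By $(\mathrm J_l)$ and Corollary 6.3, the family consisting of $X$ and $(W,I)$ is tame. Its orbit contains the chosen points. The last $l$ coordinates of its chart are bounded at these points, and by the definition of $\mu$ they satisfy $\lg\det\partial_z\ge-\mu$ at $x$.

So for almost all terms of the sequence, there are polynomials of the same degree that satisfy these bounds up to an arbitrarily small loss. Expand them in a code for $N$, which is determined by $(W,I)$. Some $l$ members of this code form the required $f$. ∎

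**Claim 7.2.** *The point $\tilde t$ is generic over $(X,W,f,y,f(x))$. In the coordinates $(\tilde t,\tilde z)$, the level set of $(y,f)$ has bounded velocity at $x$.*

*Proof.* Let $q$ be the last $l$ coordinates of a triangular chart of $X$, and use $(t,y,q)$ as coordinates. By Lemma 4.2(4), $\partial_tf$ and $\partial_qf$ are bounded at $x$. By Claim 7.1 and the choice of $X$, $\det\partial_qf\gtrsim\delta^{2\varepsilon}$. So along the level set,
$$\frac{dq}{d\tilde t}\lesssim r\delta^{-2\varepsilon}\lesssim1.$$
Since $p$ is bounded on $X|Q_r$, the velocity is bounded. The same inequality shows that $\det\partial_qf$ is a largest minor of $\partial f/\partial(\tilde t,q)$. By Lemma 4.2(2), conditioning on $\tilde t$ does not lower the entropy of $f(x)$ over $(X,W,f,y)$. This is the required independence. ∎

The analogous statement holds for $Y$.

**Claim 7.3.** *The point $(\tilde t,\tilde z)$ is Zariski generic over $(W,f,y)$. The same holds with $t$ and $y$ interchanged.*

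Assume this for the moment. By Lemma 2.1, both velocities have bounded derivatives of all orders, so Proposition 3.3 applies to $p(x)$. Claim 7.2 holds over $X$ itself, so the hypotheses persist at every smaller scale and over every admissible base. By $(\mathrm J_l)$ and Lemma 6.7, all scales between $r_0$ and $r$ are good. This contradicts the choice of $r_*$.

*Proof of Claim 7.3.* We work over $W$, and write $\tilde z=(\tilde z',\tilde z_l)$. By (5), $(\tilde t,\tilde z')$ is generic over $(f,y)$. So if the claim fails, there are $\rho\ll1$ and a polynomial $P$ with bounded coefficients such that
$$P(\tilde t,\tilde z)\lesssim\rho,\qquad\partial_{\tilde z_l}P(\tilde t,\tilde z)\approx1.$$
For the second condition, take $P$ of minimal degree in $\tilde z_l$. After rounding, $P$ is determined by a rounding of $y$.

Let $\hat x$ be obtained by adding generic noise of size $\rho w_n$ to the last coordinate of $x$. By Proposition 3.1(3), the family $\mathcal F_r$ has the same hull for $\hat x$ as for $x$. It is not tame for $\hat x$, because $P$ is still small there. We reach a contradiction by showing that it is tame.

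A small enough cube in $(t,y)$ determines a cell $V$ for $\hat x$, whose chart ends with $(\tilde z',P/\rho)$. This cell is the entire fiber: it carries all the entropy of $\hat x$ over $(t,y)$.

Shrink $I$ to the side of this cube. By $(\mathrm J_l)$ there is a cell $X^*$ above $X|Q_r$ and $V$, over the box of the former, which is determined by $\hat x$. It satisfies $h(\hat x/X^*)=h(\hat x/I)$, so it is determined by $I$.

By Lemma 4.2(3), on $X^*$ we have $\tilde z_l=g(\tilde t,y,\tilde z')+\rho u$. By Lemma 2.1, the map $(\tilde z',\tilde z_l-g)$ satisfies the hypotheses of Proposition 3.3. In the same way we obtain a cell $Y^*$ and a second map.

Proposition 3.3, $(\mathrm J_l)$ and Lemma 6.7, applied to $(X^*,Y^*)$, now give a cell for $\hat x$ over $Q_r$. By $(\mathrm J_l)$ and Corollary 6.3, $\mathcal F_r$ is tame for $\hat x$. ∎

## 8. Proof of Proposition 3.2

The statement $(\mathrm J_0)$ is trivial. Assume $(\mathrm J_{l'})$ for $l'\le l$, and let $x=(t,y,z)\in\mathbb K^k\times\mathbb K\times\mathbb K^l$. If $k=0$, then every cell lies over an interval in $y$, and $(\mathrm J_l)$ applies. So let $k\ge1$.

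A *tube* is a cell over $\mathcal O^k$. By Lemma 4.2(3), on a tube $y$ equals a semialgebraic function $g(t)$ up to the $y$-width. The tube has *degree at most $j$* if $g$ can be taken to be a polynomial of degree at most $j$. By Lemma 4.3, a tube above such a tube has the same polynomial.

Consider the following assertion about tubes $X_1,X_2$ and an arbitrary cell $V_0$:
$$\text{for every small enough cube }Q'\text{ in }t,\text{ some cell lies above }X_1,\ X_2\text{ and }V_0|Q'.\tag{6}$$
We prove (6) under each of the following hypotheses.

- $(\mathrm P_j)$: both tubes have degree at most $j$.
- $(\mathrm B_{k'})$, for $k'\ge1$: the $k'$ coordinates following $t$ are bounded, and generic over $(V_0,t)$.
- $(\mathrm P_\infty)$: no hypothesis.

The order is $(\mathrm P_0)$, then $(\mathrm B_{k'})$ by descending induction, then $(\mathrm P_j)$ by induction, and finally $(\mathrm P_\infty)$.

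The last statement implies $(\mathrm J_{l+1})$. Let $S_1,S_2$ lie over boxes $Q_1\supset Q_2$. Find $S'$ above $S_1|Q_2$ and $S_2$. Then find $T$ above $S_1$ and $S'|Q'$. By Lemma 4.4, $T$ lies above $S'$. In the same way, $(\mathrm P_j)$ joins cells of degree at most $j$ over nested cubes.

The statement $(\mathrm P_0)$ concerns three cells over boxes in $(t,y)$. If these boxes are nested, we use $(\mathrm J_l)$. Otherwise Proposition 3.4 gives a cell over a box containing all three, and we use $(\mathrm J_l)$ again.

### 8.1. Tangent tubes

**Lemma 8.1.** *Let $j\ge1$, assume $(\mathrm P_{j-1})$, and let $y$ be bounded. Let $X,X'$ be tubes of $y$-width $w_0$, with polynomials $g,g'$ of degree at most $j$ whose homogeneous parts of degree $j$ are definable over the base. Suppose that*
$$g'-g=c(\,\cdot-t)+O(w_0)$$
*for a form $c$ of degree $j$ and size $\approx1$. Then some cell has $y$-width $1$.*

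*Proof.* We may assume that $w_0\ll1$. After subtracting a form from $y$, we may also assume that $\deg g<j$.

If $j=1$, choose $i$ with $c_i\approx1$, and replace the coordinate $t_i$ by $y-c(t)$. This coordinate is constant on $X'$ and $y$ is constant on $X$, up to $w_0$. So Proposition 3.4 applies.

Let $j\ge2$, and let $w_*$ be the supremum of the $y$-widths of cells. We first show that $w_*\approx1$. If not, choose a cell of width $w\gtrsim w_0$ such that $r:=w^{1/j}\gg w_*$. Applying $(\mathrm P_{j-1})$ in the coordinate $y-c(t)$, we find a tube $X''\succeq X'$ of width at least $w$.

The cell $X''|Q_r$ has degree at most $j-1$, since $r^j=w$. So some tube $T$, with polynomial $g$, lies above $X$ and $X'|Q_r$. After joining it with an independent copy, we may assume that $x$ determines $T$.

Let $x^*=\sigma x$ be an independent copy of $x$ over $X'|Q_r$. By Lemma 6.1, $T$ is a tube for $x^*$. So is $\sigma X$, and
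$$\sigma g-g=c(\,\cdot-t)-c(\,\cdot-t^*)+O(w_0)$$
has size $\approx r$. By $(\mathrm P_{j-1})$ and Lemma 4.3, some tube for $x^*$ has width $\gtrsim r$. This contradicts $r\gg w_*$.

It remains to attain the supremum. The family $(X,X')$ is graded near scale $1$, with $k'=0$ and $w(r)=r^j$. At scale $r$, over any admissible base, the rescaled tubes satisfy our hypotheses again. So for $r'\ll r$ there is a cell above $X'|Q_r$ of width at least $r'^j$. Its restriction to $Q_{r'}$ has degree at most $j-1$, so it can be joined with $X|Q_{r'}$. By Lemma 6.7 the family is tame, and its hull has $y$-width $1$. ∎

### 8.2. Preparation

Take a cube $Q'$ in $t$ of very small side $r_0$. The restrictions of $X_1$, $X_2$ and $V_0$ to $Q'$ lie over nested boxes in $(t,y)$. By $(\mathrm J_l)$ they lie below a cell $V$ over such a box. It suffices to find a cell above
$$\mathcal F=(X_1,X_2,V).$$

*In the case $(\mathrm B_{k'})$*, the cell $V$ lies over $Q'\times\mathcal O^{k'}$. By Lemma 4.4 we may replace each $X_b$ by a very thin tube, obtained by rounding its chart coordinates other than $t$. The family is then graded for $r\ge r_0$, with $w(r)=r$. On $X_b|Q_r$, for $r\ll1$, the coordinate $y$ is affine in $t$ up to $O(r^2)$, by Lemma 2.1. We put $j=1$ in this case.

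*In the cases $(\mathrm P_j)$ and $(\mathrm P_\infty)$*, we put $k'=0$. Let $g_b$ be the function of $X_b$, and let $t_0$ be a corner of $Q'$. For a multi-index $\alpha$, let $\theta_\alpha$ be the larger of $|\partial^\alpha(g_1-g_2)(t_0)|$ and the diameter of the set of conjugates of $\partial^\alpha g_1(t_0)$ over $V$.

Add to $V$ countably many data that it determines, so that no further such data decrease any $\theta_\alpha$. Let $w_V$ be the $y$-width of $V$. In the case $(\mathrm P_j)$ the family is then graded, with
$$w(r)=\max\Big(w_V,\ \sup_\alpha\theta_\alpha r^{|\alpha|}\Big).\tag{7}$$
Indeed, on $Q_r$ the polynomial $g_1$ is invariant modulo $w(r)$ under each of the three groups. This gives the upper bound for the width, and Lemma 4.3 gives the lower bound. We take $\beta$ to consist of the normalized $t$ and $(y-g_0(t))/w(r)$, where $g_0$ is a rounding of $g_1$.

### 8.3. Proof of $(\mathrm B_{k'})$ and $(\mathrm P_j)$

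In both cases $(\mathrm P_{j-1})$ is known, and so is $(\mathrm B_{k'+1})$ if $k+k'<n$. We show that $\mathcal F$ is tame.

Fix $\varepsilon>0$, then a large integer $L$, and then a small $\kappa>0$. Put $\varrho=\delta^{2L\kappa}$. We take steps through the scales $r=\delta^{i\kappa}$. Each step has $\ell\ge\kappa$ and $\gamma\le C\kappa$.

*The stopping rule.* At scale $r$, define $\lambda$ by
$$\lg\lambda=\max_{P\in W}h(P(x)/W,V,Q_{r_0}).$$
This is the diameter of the bottom cell $V|Q_{r_0}$ inside the hull, and $\lambda\gtrsim r_0/r$.

By Lemma 4.2(2), the diameter of a polynomial on a cell is its largest derivative in the chart. Each coordinate direction of a member of $\mathcal F_{r'}$ is either tangent to the bottom cell, with bounded length, or is $r'/r$ times a coordinate direction of a member of $\mathcal F_r$. Hence
$$W(x)\bmod\max(\lambda,r'/r)\quad\text{is admissible for }\mathcal F_{r'}.\tag{8}$$
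We add these data to the base at all later scales.

We stop at the first scale $r$ with $\lambda\gg\varrho$, and take one last step to $r'=\lambda r$. We claim that the defect is then zero. If $r'\approx r_0$, this follows from Corollary 6.3, because the bottom cell is a sheet above the family.

Otherwise $\lambda\gg r_0/r$. The directions of the bottom cell are spanned by those fixing the first $k+k'$ coordinates, together with $r_0/r$ times directions of $X_1|Q_r$ and $V|Q_r$. So the diameter $\lambda$ is attained by some $P\in W$ in a direction of the first kind. Use $P$, normalized by its interval of length $\lambda$, as the next coordinate. Then $(\mathrm B_{k'+1})$ and Lemma 4.4 give a sheet above $\mathcal F_{r'}$, over any admissible base. Corollary 6.3 proves the claim.

By Lemma 6.4, the defect of $\mathcal F$ is therefore at most the sum of the $\Delta$ over all steps.

*Long and exceptional steps.* By Lemma 6.6, if $L$ is large then every step with $\ell>L\kappa$, apart from the last one, has $\Delta\le2\varepsilon\ell$. We will also set aside a number of *exceptional* steps that is bounded independently of $\kappa$. By the same lemma, each of them has $\Delta\le\varepsilon\ell+O(\kappa)$. The remaining steps satisfy $\lambda\lesssim\varrho\lesssim\rho^2$.

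The first and last $2L+1$ steps are exceptional. In the case $(\mathrm P_j)$, so are the steps at which two terms of (7) of different orders $|\alpha|$ have a ratio between $\varrho$ and $1/\varrho$. In the other steps a single order dominates. This order is not zero, because $\theta_0\lesssim w_V\lesssim\lambda w(r)$.

*Freezing the leading coefficients.* Define a finite list $\mathcal L$ of cells as follows.

- In the case $(\mathrm B_{k'})$, the list is $X_1,X_2,V$.
- In the case $(\mathrm P_j)$, it consists of $X_1$, $X_2$, and one conjugate $\sigma_\alpha X_1$ for each $|\alpha|\le j$. Here $\sigma_\alpha$ fixes $V$ and the final base. It is chosen so that $\theta_\alpha$ is realized by one of the pairs $(X_1,X_2)$ and $(X_1,\sigma_\alpha X_1)$. This is possible by the preparation of $V$.

In a remaining step, $p(\sigma_\alpha x)-p(x)\lesssim\rho^2$, which is absorbed by the noise. So every member of $\mathcal L$ is a cell for $\xi$.

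Let $\mathbf c$ record the leading coefficients of the tubes in $\mathcal L$. In the case $(\mathrm B_{k'})$, these are the slopes of $y$ at $t$, rounded at scale $\varrho$. In the case $(\mathrm P_j)$, they are the coefficients of degree $j$, rounded at scale $\varrho\max_{|\alpha|=j}\theta_\alpha$; if this scale is zero, the coefficients are admissible and we put them in the base instead. For every $S\in\mathcal L$ we have $H(\mathbf c/S)\le CL\kappa$.

Let $A_i$ consist of the base and the code at the $i$-th scale. By (8), $A_{i+2L}$ determines the $i$-th chart $p(x)$ modulo $\varrho$. So in a remaining step,
$$h(\xi/A_i,S)-h(\xi/A_i,S,\mathbf c)\le H(\mathbf c/A_i,S)-H(\mathbf c/A_{i+2L},S).\tag{9}$$
The right sides have sum $O(L^2\kappa)$. Given $\eta>0$, we also declare exceptional the $O(L^2/\eta)$ steps in which one of them exceeds $\eta\kappa$.

**Claim 8.2.** *If $\eta$ is small enough, independently of $\kappa$, then every remaining step has $\Delta\le\varepsilon\ell$.*

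*Proof.* Otherwise, blow up a sequence of such steps with $\eta\to0$, and consider any vertex. The tubes of $\mathcal L$ become tubes of degree at most $j$, with a common $y$-width $w_0$ given by the noise. Their parts of degree $j$ are determined by $\mathbf c$, up to $w_0$. By (9), the members of $\mathcal L$ remain cells, with the same charts, when these parts are added to the base.

Over this larger base there is a cell $V^*$ of $y$-width $1$:

- In the case $(\mathrm B_{k'})$, take $V$.
- In the case $(\mathrm P_j)$ with dominant order less than $j$, all the parts of degree $j$ agree. After subtracting them from $y$, use $(\mathrm P_{j-1})$ to join the pair realizing the dominant order. The join has width $1$ by Lemma 4.3.
- In the case $(\mathrm P_j)$ with dominant order $j$, the pair realizing it satisfies the hypotheses of Lemma 8.1.

Now let $c_b$ be the part of degree $j$ of $X_b$. It is determined by $X_b$. Work over $c_b$ alone, regarding the rest of the larger base as part of the cell $V^*$. In the coordinate $y-c_b(t)$, the statement $(\mathrm P_{j-1})$ gives a tube above $X_b$ and a restriction of $V^*$. This tube is a sheet above $X_b$.

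Finally, $V$ lies over a box in $(t,y)$, so by $(\mathrm J_l)$ it too lies below a sheet. Thus every edge at every vertex lies below a sheet. This contradicts Lemma 6.5. ∎

Summing over all steps, the defect of $\mathcal F$ is at most $2\varepsilon\sum\ell+O(\kappa)$. The sum of the lengths is bounded independently of $\varepsilon$ and $\kappa$. Let $\kappa\to0$ and then $\varepsilon\to0$. ∎

### 8.4. Proof of $(\mathrm P_\infty)$

For $r\ll1$, Taylor's formula and Lemma 2.1 show that the cells $X_b|Q_r$ have finite degree. So (7) holds for such $r$. By $(\mathrm P_j)$ and Lemma 4.4, over any admissible base some cell lies above $\mathcal F_r$.

Put $\theta=\max(w_V,\sup_\alpha\theta_\alpha)$, which is the limit of $w(r)$ as $\lg r\to0$. To apply Lemma 6.7, it remains to show that over any admissible base, the $y$-width $w$ at scale $1$ is $\lesssim\theta$.

Suppose that $w\gg\theta$, and let $\sigma$ fix $V$. The functions $g_1$, $g_2$ and $\sigma g_1$ agree up to $\theta$ on $t+\mathfrak m^k$. Let $P(t,y)$ be bounded on the orbit. By Lemma 4.2(4) and Proposition 3.1(3), if $P$ is small on one of $X_1,X_2,\sigma X_1$, then it is small on all three.

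The set of such $P$ is therefore $\mathcal G$-invariant, so each of them is small at every point of the orbit. But $X_1$ has $y$-width $\ll w$, so some normalized polynomial in $t$ and $p_{k+1}$ is small on $X_1$. This contradicts Proposition 3.1(2), and completes the proof of Proposition 3.2. ∎

## 9. Proof of Theorem 1

Suppose that the theorem fails for some $\varepsilon$, with $E'\geq E$ to be specified below. Then it fails for some infinitesimal $\delta$ and $\eta$. By pigeonholing, we may assume that every $T\in\mathbb T$ satisfies $|T\cap U|\ge\delta^\eta|T|$, that all weights are comparable to one number $a$, and that
$$a\,\#\mathbb T\gtrsim\delta^{-\varepsilon}|U|.\tag{10}$$

By Wongkew's estimate [18], the $\delta^N$-neighborhood of the boundary of each $T$ has volume $O(\delta^N)$. So for large $N$ we may replace $U$ by the union of the $\delta^N$-cubes in which it has density at least $\delta^\eta/4$. This preserves (10) and the bounds $|T\cap U|\gtrsim|T|$.

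Put these objects in the base. Choose $T$ with $H(T)=\lg\#\mathbb T$, and then $x\in T\cap U$ with $h(x/T)=\lg|T|$. Note that $h(x)\le\lg|U|$.

**Claim 9.1.** *The set $T$ determines a cell for $x$, with a chart of degree bounded in terms of $n$ and $E$.*

*Proof.* We induct on $n$. Let $w$ be the length of the interval containing $x$ in the fiber of $T$ over $x^\flat$, rounded down to a power of 2. Let $T^\flat$ be the set of points whose fiber contains an interval of length $w$.

We have $|T|\ge w|T^\flat|$. So the inequalities $h(x_n/T,x^\flat)\le\lg w$ and $h(x^\flat/T)\le\lg|T^\flat|$ are both equalities. By induction, $x^\flat$ has a chart.

An endpoint of the interval is a root of a polynomial defining $T$. By Taylor's formula, this polynomial or one of its $x_n$-derivatives, say $P$, satisfies $\partial_nP(x)\gtrsim P(x)/w$ and $P(x)\ne0$. After normalization, $P$ completes the chart. ∎

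Let $T'$ be an independent copy of $T$ over $x$. By Proposition 3.2 with $k=0$, and Corollary 6.3 with $\beta$ empty, the family $(T,T')$ is tame. Its code $W$ is determined by both $T$ and $T'$, and hence by $x$. By Proposition 3.1, its chart $p$ has degree bounded in terms of $n$ and $E$.

Let $\lg J=-h(x/W)$, so that $\operatorname{Jac}p(x)\approx J$. For a small $\varepsilon'>0$, put
$$S=\{z\in[0,1]^n:|p(z)|\le\delta^{-\varepsilon'},\ |\operatorname{Jac}p(z)|\ge\delta^{\varepsilon'}J\}.$$
The complexity of $S$ is bounded in terms of $n$ and $E$, and this fixes $E'$. By Bézout's theorem and the change of variables formula,
$$\lg|S|\le h(x/W)+(n+1)\varepsilon'.$$

We have $x\in T\cap S$ and $h(x/T,W)=\lg|T|$, so $|T\cap S|\ge\delta^\varepsilon|T|$. By hypothesis, the members of $\mathbb T$ with this property number $\lesssim|S|/a$. They form a $W$-definable set, so $H(T/W)\le\lg(|S|/a)$. Therefore
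$$\lg|U|\ge h(x)=H(W)+h(x/W)=H(T)-H(T/W)+h(x/W)\ge\lg(a\,\#\mathbb T)-(n+1)\varepsilon'.$$
For small $\varepsilon'$ this contradicts (10). ∎

*Proof of Corollary 2.* Fix $\varepsilon>0$ and an integer $N>2k/\varepsilon$. On a cube of side $\delta^{2/N}$, each map in $\Gamma$ is within $O(\delta^2)$ of a polynomial of degree $N$. Let $\eta<1$ be given by Theorem 1 for vertical neighborhoods of such polynomial graphs. We may assume that $\delta$ is small.

Suppose that $|T\cap U|\ge\delta^{\eta/2}|T|$. Choosing a suitable cube, we find such a neighborhood $T'\subset T$ with $|T'|\ge\delta^\varepsilon|T|$ and $|T'\cap U|\ge\delta^\eta|T'|$. By (1), the sets $T'$ with weights $c\,\delta^{q+\alpha+2p\varepsilon}$ satisfy the hypothesis of Theorem 1. This proves (1) for measurable sets and $\lambda\ge\delta^{\eta/2}$, with exponent $\alpha+(2p+1)\varepsilon$.

For $\lambda<\delta^{\eta/2}$, inequality (1) is trivial with a large power of $\lambda$. Its left side is $O(1)$, and it vanishes unless $|U|\ge\lambda\delta^n$.

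For the last assertion, cover the set by balls of small dyadic radii. Let $U_i$ be the union of the doubles of the balls of radius $2^{-i}$. In each direction, for some $i$, the graph spends a fraction at least $ci^{-2}$ of its domain in those balls. So for some $i$, this happens in at least $ci^{-2}2^{iq}$ directions that are $2^{-i}$-separated. By (1), $|U_i|\ge c\,i^{-C}2^{-i\alpha'}$. The dimension is therefore at least $n-\alpha'$ for every $\alpha'>\alpha$. ∎
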